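\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Quantum Teichm\"uller spaces and conformal blocks:\\
a proof of Verlinde's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quantization of the Teichm\"uller space of a surface with holes by
means of the quantum dilogarithm is canonically isomorphic to the Hilbert
space of Virasoro conformal blocks. This is proved in every genus, for all
positive boundary lengths and every central charge $c>25$. The isomorphism
intertwines the actions of the mapping class group and takes geodesic
lengths to the momenta of the intermediate Virasoro modules.
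\end{abstract}

\section*{Introduction}

The Teichm\"uller space is a component of the phase space of the
$SL(2,\R)$ Chern--Simons theory, and it can be quantized either through
hyperbolic geometry or through its complex structure. H.~Verlinde
conjectured that the resulting Hilbert space, with its mapping class group
action, is the space of Virasoro conformal blocks (Verlinde 1990). This
was one of the motivations for the quantization by the quantum dilogarithm
(Kashaev 1997; see also Chekhov, Fock 1999). That construction uses ideal
triangulations, and no Virasoro algebra is visible in it.

Both sides of the conjecture now exist. On the hyperbolic side the length
operators were diagonalized (Kashaev 2000; Teschner 2007), and the changes
of pants decomposition were computed (Nidaiev, Teschner 2013; Teschner,
Vartanov 2014, 2015). On the conformal side the Hilbert space of blocks was
recently constructed from the probabilistic Liouville theory (Baverez
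{\em et al.} 2026, building on Guillarmou {\em et al.} 2021). The two sides
were compared in the physics literature under analytic assumptions on the
blocks (Ponsot, Teschner 1999; Teschner 2003; Teschner, Vartanov 2015).
Liu {\em et al.} (2025) report a proof of the Ponsot--Teschner formula for
the four-holed sphere; I have not seen that proof and do not use it. I know
of no proof of the conjecture for general surfaces.

The aim of this paper is to give one (Theorem~\ref{main}). It is known that
the monodromy of a degenerate field acts on formal blocks by the same
difference operators as the geodesic lengths (Alday {\em et al.} 2010;
Drukker {\em et al.} 2010). A difference expression, however, has many
self-adjoint realizations, and the blocks are given only for almost all
real momenta. Two observations remove these difficulties. First, the
null-vector equation can be solved globally from an {\em arbitrary}
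holomorphic function on the Teichm\"uller space, so its monodromy is a
continuous operator on such functions, defined independently of any
channel. Second, for one of the two dual degenerate fields the shift of
the momentum is shorter than the distance to the first zero of the Kac
determinant. The difference operator is then essentially self-adjoint on a
domain common to both theories.

Sect.~\ref{section1} contains the self-adjointness result and a uniqueness
theorem which characterizes the quantum Teichm\"uller space. In
Sect.~\ref{section2} the conformal blocks are shown to satisfy its
hypotheses. The constructions of the two sides are quoted as
Theorems~\ref{teich} and~\ref{liouville}.

\section{Length representations}\label{section1}
\subsection{Notation}

Fix $0<b<1$ and put
\[
Q:=b+b^{-1},\qquad c:=1+6Q^2,\qquad \Delta(P):=Q^2/4+P^2 .
\]
The Planck constant of (Kashaev 1997) is $\hbar=\pi b^2$. Let
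$\R_+:=(0,\infty)$ and
\[
\E:=L^2(\R_+,\mu\,dP),\qquad \mu(P):=4\sinh(2\pi bP)\sinh(2\pi P/b).
\]
Elements of $\E$ are extended to $\R$ as even functions. We write
$(f,g):=\int_0^\infty fg\,\mu\,dP$ for the {\em bilinear} pairing, and $L$
for the operator of multiplication by $2\cosh 2\pi bP$. A product sign
with subscripts $\pm$ runs over all independent choices of the signs.

Let $\Sigma$ be an oriented surface of genus $g$ with $s$ holes,
$2g-2+s>0$, and let $d:=3g-3+s$. The holes carry labels
$\mathbf p\in\R_+^s$; a label $P$ stands for the length $4\pi bP$. The
group of mapping classes which preserve each hole is denoted $M_\Sigma$.

\begin{definition}
A {\rm marking} of $\Sigma$ is an isotopy class of a pants decomposition
together with a trivalent graph which has one vertex in each pair of
pants, one edge across each curve, and one leg ending on each hole.
\end{definition}

Any two markings are connected by moves of three kinds (Moore, Seiberg
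1989; Bakalov, Kirillov 2000). A {\em braiding} exchanges two legs of a
pair of pants; Dehn twists are compositions of braidings. An {\em F-move}
takes place in a four-holed sphere and replaces the curve around the holes
$1,2$ by the curve around the holes $2,3$. An {\em S-move} takes place in
a one-holed torus and exchanges the curve with the loop of the graph.
These two subsurfaces are called simply {\em the sphere} and
{\em the torus}.

\subsection{The dual length operator}

For the sphere with labels $P_1,\dots,P_4\in\R_+$ put
$L_j:=2\cosh2\pi bP_j$, $a:=b$, and
\begin{align*}
w(P)&:=16\,\frac{\sinh(2\pi P/b)}{\sinh 2\pi bP}\prod_{\pm,\pm}
\bigl(\cosh\pi b(P\pm P_1\pm P_2)\bigr)^{1/2}
\prod_{\pm,\pm}\bigl(\cosh\pi b(P\pm P_3\pm P_4)\bigr)^{1/2},\\
V(P)&:=\frac{(L_2L_3+L_1L_4)\cos\pi b^2+(L_1L_3+L_2L_4)\cosh2\pi bP}
{\cosh4\pi bP-\cos2\pi b^2}.
\end{align*}
For the torus with label $P_0\in\R_+$ put $a:=b/2$ and
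\[
w(P):=4\cosh(2\pi P/b)\prod_\pm\bigl(\cosh\pi b(2P\pm P_0)\bigr)^{1/2},
\qquad V:=0 .
\]
In both cases $V$ is real and bounded on $\R$. The function $w$ is even,
positive on $\R$, and holomorphic on the strip $|\im P|\le a/2$. Its only
zeros there are simple ones at $\pm ia/2$, and
$|w|\asymp e^{2\pi Q|\re P|}$ at infinity.

Let $\mathcal D$ be the space of even functions which are holomorphic near
the strip $|\im P|\le a$ and are $O(e^{-\epsilon|P|^2})$ on it for some
$\epsilon>0$. Define $D\colon\mathcal D\to\E$ by
\begin{equation}\label{D}
(Dg)(P):=\sum_\pm\frac{w(P\pm ia/2)}{\mu(P)}\,g(P\pm ia)+V(P)g(P).
\end{equation}
By evenness, for $f\in\E$ and $g\in\mathcal D$,
\begin{equation}\label{form}
(f,(D-V)g)=\int_\R f(P)\,w(P+ia/2)\,g(P+ia)\,dP .
\end{equation}
The operator $D$ commutes with complex conjugation, and a shift of the
contour in (\ref{form}) shows that it is symmetric.

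\begin{proposition}\label{sa}
The operator $D$ is essentially self-adjoint. A bounded operator which
commutes with $L$ and with the closure $\overline D$ is a scalar.
\end{proposition}

\begin{proof}
Let $f$ lie in the domain of $D^*$, and let $k:=(D^*-V)f$. The function
$\theta(P):=(\cosh P)^{\pi Q}$ is holomorphic and has no zeros for
$|\im P|\le1$. By the properties of $w$, the functions
\[
u(P):=\frac{f(P)\,w(P+ia/2)}{\theta(P+ia)},\qquad
v(P):=\frac{k(P)\mu(P)}{2\theta(P)}
\]
belong to $L^2(\R)$. Put $g=\varphi/\theta$ in (\ref{form}), where
$\varphi=e^{-P^2}\cos rP$, $r\in\R$. This gives
$\int u(P)\varphi(P+ia)\,dP=\int v\varphi\,dP$. Writing
$u(P)=\int\hat u(t)e^{itP}dt$, we obtain
\begin{equation}\label{fourier}
e^{at}\hat u(t)+e^{-at}\hat u(-t)=2\hat v(t).
\end{equation}
For $t>0$ the last two terms are square integrable. Hence
$e^{at}\hat u\in L^2(\R)$, and by the Paley--Wiener theorem $u$ extends to
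a function of the Hardy class $H^2$ of the strip $-a<\im P<0$.

Thus $f$ extends holomorphically to this strip and, by evenness, to the
opposite one. The two extensions of $Pf(P)$ have the same locally square
integrable boundary values on $\R$, so they join holomorphically. Since
$Pf(P)$ is odd, $f$ itself is holomorphic for $|\im P|<a$. Moreover,
$f\theta$ is of class $H^2$ for $|\im P|<a/2$.

Eqn~(\ref{fourier}) says that $v$ is the even part of $u(P-ia)$. Moving
the contour up by $a/2$, we find
\[
(\bar f,k)=\int_\R\overline{f(\bar P)}\,\theta(P)\,u(P-ia)\,dP
=\int_\R w(P)\,|f(P-ia/2)|^2\,dP\in\R .
\]
So $D^*$ is symmetric, which proves the first statement.

The operators in the second statement form a von Neumann algebra of
multiplication operators. If the indicator of a set belongs to it, then
its product with $e^{-P^2}$ lies in the domain of $D^*$ and is therefore
analytic. The set or its complement must have measure zero.
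\end{proof}

\subsection{A uniqueness theorem}

\begin{definition}\label{lr}
A {\rm length representation} of $(\Sigma,\mathbf p)$ is a Hilbert space
$\mathcal H$ with a projective unitary action of $M_\Sigma$ and with
unitary maps $I_\sigma\colon\mathcal H\to\E^{\otimes d}$, one for each
marking $\sigma$, the variables being the labels of the curves of
$\sigma$. Up to constant phases, $I_{m\sigma}m=I_\sigma$ for
$m\in M_\Sigma$, and for a move $\sigma\to\sigma'$ the operator
$I_{\sigma'}I_\sigma^{-1}$ has the following form.
\begin{enumerate}
\item For a braiding of the legs $1,2$ of a pair of pants it is the
multiplication by $e^{\pi i(P_3^2-P_1^2-P_2^2)}$.
\item For an F-move or an S-move it is a unitary operator $K$ in the
variable of the changed curve, depending only on the boundary labels of
the sphere or the torus. It satisfies
\[
K^{-1}LK=\overline D,\qquad KLK^{-1}=\overline{D'} .
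\]
Here $D'=D$ for the torus, while for the sphere $D'$ is $D$ with $P_1$ and
$P_3$ exchanged.
\item For the F-move, $K$ commutes with complex conjugation and is
strongly continuous in $(P_1,\dots,P_4)\in\R_+^4$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{unique}
For any two length representations of $(\Sigma,\mathbf p)$ there is a
unitary map $U\colon\mathcal H\to\tilde{\mathcal H}$ such that
$\tilde I_\sigma U=I_\sigma$ up to a phase for every $\sigma$. It
intertwines the projective actions of $M_\Sigma$. Up to a phase, it is the
only unitary map which intertwines the multiplications by the labels of
all curves of all markings.
\end{theorem}

\begin{proof}
Put $U_\sigma:=\tilde I_\sigma^{-1}I_\sigma$. We show that each move
changes $U_\sigma$ by a constant phase. For braidings this is clear. For
the other moves $K^{-1}\tilde K$ commutes with $L$ and $\overline D$, so
by Proposition~\ref{sa} it is a scalar function $\chi$ of the boundary
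labels.

For the F-move $\chi$ is real, unimodular and continuous on $\R_+^4$,
hence constant. For the S-move use the relation $(ST)^3=S^2$ between moves
in the torus, where $T$ is a Dehn twist. None of these moves affects
$P_0$. So $\chi(P_0)^3$ and $\chi(P_0)^2$ are proportional operators, and
$\chi(P_0)$ is a constant phase.

Thus $U:=U_\sigma$ has the first property, and $U_{m\sigma}m=mU_\sigma$
gives the second. Two maps as in the last statement differ by the
multiplication by a function of the labels of $\sigma$. This function
commutes with $\overline D$ in each variable. By Proposition~\ref{sa} it
is independent of each variable.
\end{proof}

\subsection{The quantum Teichm\"uller space}

Let $s>0$. Kashaev (1997) assigns a copy of $L^2(\R)$ to each triangle of
a decorated ideal triangulation and a quantum dilogarithm to each flip.
Splitting off the factor which quantizes the homology of the closed
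surface and fixing the boundary lengths $4\pi b\mathbf p$, one obtains a
Hilbert space $\mathcal K(\Sigma,\mathbf p)$ with a projective action of
$M_\Sigma$ and a length operator for each simple closed curve (Teschner
2007).

\begin{theorem}[Teschner 2007; Nidaiev, Teschner 2013; Teschner, Vartanov
2014, 2015]\label{teich}
There are unitary maps
$I_\sigma\colon\mathcal K(\Sigma,\mathbf p)\to\E^{\otimes d}$, covariant
under $M_\Sigma$, which take the length operators of the curves of
$\sigma$ to the variables $4\pi bP$. Braidings act as in
Definition~\ref{lr}. F-moves and S-moves act in the variable of the
changed curve, by kernels $K(P',P)$ which depend only on the boundary
labels. As a function of $P$, such a kernel is even, holomorphic and of at
most exponential growth on $|\im P|\le a$, and it is an eigenfunction of
the difference expression (\ref{D}) with eigenvalue $2\cosh2\pi bP'$. The
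same holds for the inverse move, with $D'$. The kernel of the F-move is
the $b$-$6j$ symbol, which is real and continuous in its six arguments.
\end{theorem}

Formula (\ref{D}) is the Fenchel--Nielsen form of the dual length operator
in (Teschner, Vartanov 2014, Sect.~5.4; 2015), rewritten for the measure
$\mu$. The sign of the braiding phase depends on an orientation
convention, which we choose to agree with that for the blocks below.

By a shift of the contour in (\ref{form}), Theorem~\ref{teich} gives
$KDg=LKg$ for $g\in\mathcal D$. So $K^{-1}LK$ is a self-adjoint extension
of $D$, and it equals $\overline D$ by Proposition~\ref{sa}. The inverse
move is treated in the same way. Hence $\mathcal K(\Sigma,\mathbf p)$ is a
length representation.

\section{Conformal blocks}\label{section2}
\subsection{The Hilbert space of blocks}

Now regard the holes as marked points, and a label $P$ as the Verma module
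of weight $\Delta(P)$. Let $\Gamma_b$ be the double gamma function, so that
\begin{equation}\label{gamma}
\Gamma_b(x+b)=\sqrt{2\pi}\,b^{bx-1/2}\,\Gamma_b(x)/\Gamma(bx),
\end{equation}
and put
\[
C(P_1,P_2,P_3):=
\frac{\prod_{\pm,\pm,\pm}\Gamma_b(Q/2\pm iP_1\pm iP_2\pm iP_3)}
{\prod_{j=1}^3\prod_\pm\Gamma_b(Q\pm2iP_j)} .
\]
For a marking $\sigma$, let $\Phi_\sigma$ be the Virasoro block, as a
series in the plumbing parameters, multiplied by $C^{1/2}$ for each pair
of pants. Up to a factor depending only on $\mathbf p$, the product of the
functions $C$ and the measures $\mu$ is the product of the DOZZ structure
constants.

\begin{theorem}[Baverez {\em et al.} 2026]\label{liouville}
For almost all labels the series $\Phi_\sigma$ converges and extends to a
holomorphic section of a line bundle over the Teichm\"uller space
$\T_\Sigma$. The vectors $\Phi_\sigma(X)$, $X\in\T_\Sigma$, belong to
$\E^{\otimes d}$ and span a dense subspace. Up to a constant,
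$\|\Phi_\sigma(X)\|^2$ is the Liouville correlation function. For two
markings, after the natural identification of the line bundles,
$\Phi_{\sigma'}(X)=K_{\sigma'\sigma}\Phi_\sigma(X)$ with a unitary
operator $K_{\sigma'\sigma}$ independent of $X$.
\end{theorem}

In the notation of that paper $\gamma=2b$, and the weights are $Q+2iP$,
$P\ne0$. The norm of $\Phi_\sigma$ is locally bounded, so $\Phi_\sigma$ is
holomorphic as a vector-valued section. Identifying the spaces
$\E^{\otimes d}$ through the operators $K_{\sigma'\sigma}$, one obtains the
{\em Hilbert space of blocks} $\mathcal V(\Sigma,\mathbf p)$, with maps
$I_\sigma$ and a projective action of $M_\Sigma$. We have to show that it
is a length representation.

A half twist turns a plumbing parameter through the angle $\pi$, so
braidings act as required. For the other moves, let $\T$ be the
Teichm\"uller space of the sphere or the torus. On the sphere put the
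marked points at $0,z,1,\infty$. The two blocks are
\begin{gather*}
F^s_{1234}(P,z)=z^{\Delta(P)-\Delta(P_1)-\Delta(P_2)}\sum_{n\ge0}a_n(P)z^n,\\
F^t_{1234}(P,z)=F^s_{3214}(P,1-z).
\end{gather*}
On the torus $\mathbb C/(\mathbb Z+z\mathbb Z)$ they are
\begin{gather*}
F^s(P,z)=\sum_{n\ge0}a_n(P)\,e^{2\pi iz(P^2+n-1/24)},\\
F^t(P,z)=(-iz)^{-\Delta(P_0)}F^s(P,-1/z).
\end{gather*}
In both cases $a_0=1$. The normalized blocks are denoted $\Phi^s$ and
$\Phi^t$. Thus $\Phi^s=NF^s$, where $N(P)^2$ is
$C(P_1,P_2,P)C(P_3,P_4,P)$ or $C(P_0,P,P)$. Theorem~\ref{liouville}
provides a unitary operator $K$ in $\E$ with
\[
\Phi^t(\cdot,z)=K\Phi^s(\cdot,z).
\]

The same $K$ implements the move inside any larger surface, up to a phase
depending on $P_0$ for the torus. Indeed, expand $\Phi_\sigma$ and
$\Phi_{\sigma'}$ in the plumbing parameters of their common curves. By the
Ward identities, corresponding coefficients are obtained from $\Phi^s$ and
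$\Phi^t$ by one and the same differential operator in $z$, independent of
$P$. So $K$ takes one expansion to the other, and
$K\Phi_\sigma=\Phi_{\sigma'}$ by analytic continuation.

\begin{proposition}\label{cont}
For the sphere, $K$ commutes with complex conjugation and is strongly
continuous in the four labels.
\end{proposition}

\begin{proof}
For $0<z<1$ the vectors $\Phi^s(\cdot,z)$ and $\Phi^t(\cdot,z)$ are real
and span dense subspaces. This gives the first statement. For the second
it suffices to show that these vectors are continuous in the labels. Put
\[
G_{1234}(z):=\int_0^\infty N^2\Bigl(\sum_n|a_n|z^{P^2+n}\Bigr)^2\mu\,dP .
\]
It is enough to bound $G_{1234}(z)$ locally uniformly in the labels for
each $z\in(0,1)$. A bound at $z'>z$ then makes the part of
$\Phi^s(\cdot,z)$ with large $P^2+n$ uniformly small.

The coefficient $a_n$ is the scalar product of two vectors of level $n$ in
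a unitary Verma module, one depending on $(P_1,P_2)$ and the other on
$(P_4,P_3)$. So $a_n\ge0$ for the labels $1221$, and
\begin{equation}\label{cs}
G_{1234}^2\le G_{1221}\,G_{4334}.
\end{equation}
For equal labels $G_{1111}(z)=\int z^Ed\nu(E)$ with a positive measure
$\nu$, and the unitarity of $K$ gives $G_{1111}(1-z)=\lambda G_{1111}(z)$,
where $\lambda$ is an explicit power of $z/(1-z)$. Now argue as in
(Hartman {\em et al.} 2014). For $z<1/2$,
\[
G_{1111}(z)\le\int_{E\le E_0}z^Ed\nu+
\Bigl(\frac z{1-z}\Bigr)^{E_0}\lambda\,G_{1111}(z).
\]
For large $E_0$ the last term is at most half of the left side, and the
integral is locally bounded in $P_1$. This bounds $G_{1111}$ at $z$ and at
$1-z$, hence on all of $(0,1)$ by monotonicity. By unitarity again,
$G_{1221}(z)$ is at most an explicit multiple of $G_{2211}(1-z)$. Two
applications of (\ref{cs}) finish the proof.
\end{proof}

\subsection{The transport operator}

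Add a point $y$ carrying the degenerate field of weight
$\delta:=-1/2-3b^2/4$, and let $\Delta_j$ denote the weights at the other
points. Blocks with this extra point satisfy the null-vector equation
(Belavin {\em et al.} 1984; Eguchi, Ooguri 1987). On the sphere it reads
\begin{multline*}
\Bigl(b^{-2}\partial_y^2+\frac{z(z-1)}{y(y-1)(y-z)}\partial_z
-\frac{2y-1}{y(y-1)}\partial_y+\frac{\Delta_1}{y^2}
+\frac{\Delta_2}{(y-z)^2}\\
+\frac{\Delta_3}{(y-1)^2}
+\frac{\Delta_4-\Delta_1-\Delta_2-\Delta_3-\delta}{y(y-1)}\Bigr)\Psi=0 .
\end{multline*}
On the torus, in the notation of Weierstrass with $\eta_1=\zeta(1/2)$, it
reads
\[
\bigl(b^{-2}\partial_y^2+2\pi i\,\partial_z-(\zeta(y)-2\eta_1y)\partial_y
+\Delta_0\wp(y)+2\eta_1(\Delta_0+\delta)\bigr)\Psi=0 .
\]
These equations are covariant under $(y,z)\mapsto(1-y,1-z)$ and
$(y,z)\mapsto(y/z,-1/z)$, respectively. At a marked point of weight
$\Delta(A)$ the exponents are $e(\pm A)$, where
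\[
e(A):=bQ/2+ibA=\Delta(A+ib/2)-\Delta(A)-\delta .
\]
Let $t$ be a constant multiple of the difference between $y$ and that
point. A solution {\em of type $A$ with coefficient $F$} is one of the
form $t^{e(A)}(F(z)+O(t))$, the bracket being holomorphic in $(t,z)$.

\begin{proposition}\label{bpz}
Let $\re A\ne0$. Each $F\in\mathcal O(\T)$ is the coefficient of a unique
solution of type $A$. This solution continues to the universal cover of
the space of all pairs $(y,z)$. Each solution on that cover is a unique
sum of solutions of types $A$ and $-A$. These correspondences are
continuous for locally uniform convergence.
\end{proposition}

\begin{proof}
Near the marked point $Y:=(\Psi,t\partial_t\Psi)$ satisfies
\[
t\partial_tY=\Bigl(M+\sum_{k\ge1}t^kB_k\Bigr)Y .
\]
Here $M$ is a constant matrix with eigenvalues $e(\pm A)$, and the $B_k$
are first order differential operators in $z$ with coefficients bounded by
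$C_0^k$. The operator $W=1+\sum_{n\ge1}t^nW_n$ defined by
\[
(n-\operatorname{ad}M)W_n=\sum_{k=1}^nB_kW_{n-k},\qquad W_0=1,
\]
reduces the system to $t\partial_tY=MY$. Since $2ibA\notin\R$, the inverse
of $n-\operatorname{ad}M$ exists and is $O(1/n)$. Measure operators in the
supremum norms on two concentric small discs in $z$ whose radii differ by
$\rho\le1$. In the recursion spend the part $\rho/n$ of this gap on $B_k$.
The resulting factor $n$ is cancelled by the $O(1/n)$, and induction gives
$\|W_n\|\le(C_1/\rho)^n$. The coefficients of $W^{-1}$ obey the same
estimate. So both series converge for small $t$, which proves all the
local statements.

Away from the marked points, after multiplication by a nonvanishing
function, the equation has the form
$\partial_y^2\Psi=(\beta_0+\beta_1\partial_z)\Psi$. On any bidisc where
$\beta_0,\beta_1$ are bounded, the $k$-th term of the Picard series
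involves $2k$ integrations in $y$ and at most $k$ derivatives in $z$. It
is therefore bounded by $C_2^k(k/\rho)^k/(2k)!$. The series converges for
every $\rho>0$. Hence solutions continue along any path in $y$ with no
loss of the domain in $z$, and the local solutions glue by uniqueness.
\end{proof}

Given an arc between marked points, define a continuous operator $R(A,B)$
in $\mathcal O(\T)$ as follows. Take the solution of type $A$ with
coefficient $F$ at the beginning of the arc, continue it to the end, and
let $R(A,B)F$ be the coefficient of its part of type $B$.

To compute this operator on blocks, recall two algebraic facts.
\begin{enumerate}
\item[(i)] The formal block in which $y$ fuses with the point of weight
$\Delta(A)$ into the module with label $A+ib/2$ is a formal solution of
type $A$. Its coefficient is the block without $y$, with the label
$A+ib/2$ at that point.
\item[(ii)] Expand a formal block in the plumbing parameter, keeping $y$
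fixed in a pair of pants with labels $A,B,B'$. By the Ward identities each
coefficient is a differential operator in $y$ applied to a local solution
of the hypergeometric equation, and the operator does not depend on the
choice of this solution. So Gauss's connection formula applies
coefficientwise. Along the seam, the solution of type $A$ contains that of
type $B$ with the factor
\[
h(A,B;B'):=\frac{\Gamma(1+2ibA)\,\Gamma(-2ibB)}
{\prod_\pm\Gamma\bigl(\frac12+ib(A-B\pm B')\bigr)} .
\]
\end{enumerate}

These formal rules hold analytically. Let $F\in\mathcal O(\T)$ be a block
with $\re P\ne0$, and $\Psi$ the solution with coefficient $F$. Keep $y$
in the first pair of pants. By uniqueness, $\Psi$ is a power of the
plumbing parameter times a single-valued function of it. By (i) its
Laurent coefficients are those of the formal block, first near the marked
point and then, by continuation in $y$, in the whole pair of pants. If the
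arc stays there, (ii) computes $R(A,B)F$.

Otherwise the arc enters the neck, which has coordinates $u,v$ with $uv$
the plumbing parameter. By (ii), $\Psi=\Psi^++\Psi^-$, where $\Psi^\pm$
are eigenvectors of the monodromy of $y$ around the neck. The eigenvalues
are distinct, so $\Psi^\pm$ are again global solutions. Each is a monomial
in $u,v$ times a single-valued function on a punctured bidisc, and its
Laurent series is the formal block with $y$ in the neck. This convergent
double series may be re-expanded with $y$ fixed beyond the neck, and (ii)
applies once more. In particular, each of the two blocks which appear at
the end of the arc belongs to $\mathcal O(\T)$.

\begin{proposition}\label{lambda}
There is a continuous operator $\Lambda$ in $\mathcal O(\T)$ such that,
for almost every real $P$,
\begin{align}
\Lambda\Phi^t(P,\cdot)&=2\cosh(2\pi bP)\,\Phi^t(P,\cdot),\label{lt}\\
\Lambda\Phi^s(P,\cdot)&=\sum_\pm\frac{w(P\pm ia/2)}{\mu(P)}
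\Phi^s(P\pm ia,\cdot)+V(P)\Phi^s(P,\cdot).\label{ls}
\end{align}
The shifted blocks in (\ref{ls}) belong to $\mathcal O(\T)$.
\end{proposition}

The proof is the following computation.

\subsubsection{The sphere}

Take the arc from $z$ to $1$, with $t=y-z$ and $t=1-y$ at its ends. The
rules above give
\begin{align*}
R(A,B)F^t(P)&=h(A,B;P)\,F^t(P),\\
R(A,B)F^s(P)&=\sum_{x=\pm P}h(A,x;P_1)\,h(-x-ib/2,B;P_4)\,F^s(x+ib/2).
\end{align*}
The labels at $(z,1)$ are $(A+ib/2,B)$ on the left and $(A,B+ib/2)$ on the
right. Hence the operator
\[
\Lambda:=\frac{4\pi^2}{\kappa}R(P_2,-P_3-ib/2)\,R(-P_2-ib/2,P_3)
-2\cosh2\pi b(P_2+P_3+ib/2),
\]
\[
\kappa:=\Gamma(1+2ibP_2)\,\Gamma(1+b^2-2ibP_2)\,\Gamma(-2ibP_3)\,
\Gamma(2ibP_3-b^2),
\]
restores the labels. The reflection formula for $\Gamma$ gives (\ref{lt}).
It also gives
\begin{equation}\label{raw}
\Lambda F^s(P)=r(P)F^s(P+ia)+r(-P)F^s(P-ia)+\tilde V(P)F^s(P),
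\end{equation}
where $r$ is written in (\ref{r}) below, and
\begin{gather*}
\tilde V(P)=v(P)+v(-P)-2\cosh2\pi b(P_2+P_3+ib/2),\\
v(P)=\frac{\bigl(L_1+2\cosh2\pi b(P+P_2+\frac{ib}2)\bigr)
\bigl(L_4+2\cosh2\pi b(P+P_3+\frac{ib}2)\bigr)}
{4\sinh(2\pi bP)\sinh2\pi b(P+\frac{ib}2)} .
\end{gather*}
Both $V$ and $\tilde V$ are even in $P$, rational in $e^{2\pi bP}$, and
tend to zero as $P\to\pm\infty$. The poles of $v(P)+v(-P)$ at the zeros of
$\sinh2\pi bP$ cancel. If $b^2\ne1/2$, the residues of both functions at
$-ib/2$ and at $-ib/2+i/(2b)$ are
\[
\frac{i(L_1+L_2)(L_4+L_3)}{8\pi b\sin\pi b^2}\qquad\mbox{and}\qquad
\frac{i(L_1-L_2)(L_4-L_3)}{8\pi b\sin\pi b^2}.
\]
Hence $\tilde V=V$. For $b^2=1/2$ this identity follows by continuity.

\subsubsection{The torus}

Take the arc from $0$ to $z$, with $t=-iy$ and $t=-i(z-y)$ at its ends.
Put $A:=-P_0-ib/2$ and
\[
\Lambda:=\frac{\Gamma(\frac12+ibA)\,\Gamma(\frac12-ibA)}
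{\Gamma(1+2ibA)\,\Gamma(-2ibA)}\,R(A,A).
\]
For $F^s$ the arc crosses the neck once, so
\[
R(A,A)F^s(P)=\sum_{x=\pm P}h(A,x;x)\,h(-x-ib/2,A;x+ib/2)\,F^s(x+ib/2).
\]
This is (\ref{raw}) with $\tilde V=0$.

For $F^t$ use the coordinate $e^{2\pi iy/z}$, in which the arc is the unit
circle. Deform it into a path which goes from $1$ towards $0$, makes a
full turn, and returns. The two quarter turns at its ends give the factor
$e^{\pi ie(A)}$. The full turn multiplies the part of type $x$ by
$e^{2\pi i(\Delta(x+ib/2)-\Delta(x))}$, and the two radial segments give
$h(A,x;x)h(x,A;x)$. So $\Lambda$ multiplies $F^t(P)$ by
\[
e^{\pi ie(A)}\sum_{x=\pm P}e^{-2\pi bx-\pi ib^2/2}\,
\frac{i\cosh\pi b(A-2x)}{\sinh2\pi bx}=2\cosh2\pi bP .
\]

\subsubsection{Normalization}

For the sphere let $m=2$, and let $\alpha$ run over the eight numbers
$bQ/2-ib(P\pm P_1\pm P_2)$ and $bQ/2-ib(P\pm P_3\pm P_4)$. For the torus
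let $m=1$ and $\alpha=bQ/2-ib(2P\pm P_0)$. The coefficient in (\ref{raw})
is
\begin{equation}\label{r}
r(P)=\frac{(2\pi)^{2m-2}}{\prod_\alpha\Gamma(\alpha)}
\prod_{j=0}^{m-1}\Gamma(jb^2-2ibP)\,\Gamma(1+(j+1)b^2-2ibP).
\end{equation}
Since $b<Q/2$, the function $N$ is holomorphic and has no zeros for
$|\im P|\le a$. By (\ref{gamma}),
\[
\frac{N(P+ia)^2}{N(P)^2}=
\prod_\alpha\frac{\Gamma(1-\alpha)}{\Gamma(\alpha)}
\prod_{j=0}^{m-1}\frac{\Gamma(1+(j+1)b^2-2ibP)^2}{\Gamma(1-jb^2+2ibP)^2}.
\]
The reflection formula now shows that the two sides of
\[
\mu(P)\,r(P)\,N(P)/N(P+ia)=w(P+ia/2)
\]
have equal squares on $-a\le\im P\le0$. At $P=-ia/2$ both sides equal
$b^{-2}(L_1+L_2)(L_3+L_4)$ for the sphere and $4\cosh\pi bP_0$ for the
torus. So they are equal, and (\ref{raw}) becomes (\ref{ls}). This
completes the proof of Proposition~\ref{lambda}.

\subsection{The isomorphism}

\begin{proposition}\label{key}
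For the sphere and the torus, $K^{-1}LK=\overline D$ and
$KLK^{-1}=\overline{D'}$.
\end{proposition}

\begin{proof}
Put $Z:=K^{-1}LK$ and $\Phi_z:=\Phi^s(\cdot,z)$. Since $\Lambda$ is
continuous, $(\Lambda F)(z)$ is the integral of $F$ against a measure with
compact support in $\T$. So $\Lambda$ acts on $\E$-valued holomorphic
functions, commutes with $K$, and can be computed for almost every $P$
separately. By (\ref{lt}), $\Phi_z$ lies in the domain of $Z$, and
$Z\Phi_z=(\Lambda\Phi)_z$.

{\em The vectors $\Phi_z$ span a core of $Z$.} Let $k\in\E$ satisfy
$(k,(L+i)\Phi^t(\cdot,z))=0$ for all $z$; we must show that $k=0$. Up to a
factor independent of $P$, one has $\Phi^t=\sum_nc_n(P)q^{P^2+n}$, where
$q$ is the plumbing parameter and $c_0>0$. Cauchy's estimate on a small
circle $|q|=\rho$ bounds the vectors $c_n\rho^{P^2+n}$ in $\E$ uniformly
in $n$. Therefore, with $k_1:=(L+i)k$,
\[
\sum_n\int_0^\infty k_1c_n\,q^{P^2+n}\mu\,dP=0,\qquad 0<q<\rho,
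\]
with absolute convergence. This is the Laplace transform of a measure in
the variable $E=P^2+n$, so the measure vanishes. On $0<E<1$ only $n=0$
contributes, whence $k_1=0$ for $P^2<1$. Induction on the unit intervals
gives $k_1=0$.

{\em One has $(g,Z\Phi_z)=(Dg,\Phi_z)$ for $g\in\mathcal D$.} Now let $q$
be the plumbing parameter of $\Phi^s$, and drop the power of $q$ which is
independent of $P$. Let $\Phi_\pm$ be the two shifted terms of (\ref{ls}).
Their sum is an $\E$-valued holomorphic function. When $q$ goes around
zero, $\Phi_\pm$ is multiplied by $e^{2\pi i(P^2-a^2)\mp4\pi aP}$. Solving
the resulting two linear equations shows that $\tanh(P)\Phi_\pm$ is
bounded in $L^2(\R,\mu\,dP)$, locally uniformly in $z$. As $\mu=O(P^2)$ at
zero, $e^{4\pi a|P|}g\Phi_+$ is locally uniformly bounded in
$L^1(\R,\mu\,dP)$. By Cauchy's estimate we may integrate the series of
$g\Phi_+$ term by term for small $q>0$:
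\[
(g,(Z-V)\Phi_z)=\sum_n\int_\R g(P)\,w(P+ia/2)\,(Na_n)(P+ia)\,
q^{(P+ia)^2+n}dP .
\]
By the Kac determinant formula the rational functions $a_n$ have poles
only for $|\im P|\ge Q/2>a$. The function $N$ is holomorphic for
$|\im P|\le a$, and Stirling's formula for $\Gamma_b$ gives
$\log|N|=O(1+|P|^2)$ there. So for small $q$ each contour can be moved to
$\R-ia$. The resulting series is that of $\Phi_z$, which converges in
$\E$, and by (\ref{form}) its sum is $((D-V)g,\Phi_z)$. The identity
extends to all $z$ by analyticity.

Thus $Z$ agrees with $D^*$ on a core of $Z$. Both operators are
self-adjoint, the second by Proposition~\ref{sa}, so $Z=\overline D$.
Finally, $K^{-1}$ is the operator $K$ for the labels $3214$ in the case of
the sphere, and $K^{-1}=K$ for the torus.
\end{proof}

Propositions~\ref{cont} and~\ref{key} show that
$\mathcal V(\Sigma,\mathbf p)$ is a length representation. Together with
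Theorem~\ref{unique} this proves Verlinde's conjecture.

\begin{theorem}\label{main}
Let $0<b<1$, $s>0$, $2g-2+s>0$ and $\mathbf p\in\R_+^s$. There is a
unitary map
\[
U\colon\mathcal K(\Sigma,\mathbf p)\to\mathcal V(\Sigma,\mathbf p)
\]
from the quantum Teichm\"uller space at $\hbar=\pi b^2$ onto the Hilbert
space of Virasoro blocks at $c=1+6(b+b^{-1})^2$, which takes the length
operator of every simple closed curve to $4\pi b$ times the label of the
Virasoro module on that curve. This map is unique up to a phase. It
intertwines the projective actions of $M_\Sigma$ and of all changes of
marking.
\end{theorem}

In particular, the quantum Teichm\"uller space contains the vectors
$U^{-1}I_\sigma^{-1}\Phi_\sigma(X)$, $X\in\T_\Sigma$. They define a
holomorphic $M_\Sigma$-equivariant map from $\T_\Sigma$ to the projective
space of $\mathcal K(\Sigma,\mathbf p)$, and they span a dense subspace.
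Their wave functions in any length representation are the normalized
Virasoro blocks, and their squared norms are, up to a constant, the
Liouville correlation functions. The operators $K$ are local, so for
closed surfaces as well the mapping class group acts on the blocks through
the kernels of Theorem~\ref{teich}.

\section*{Summary}

The quantum Teichm\"uller space is determined by its factorization along
pants decompositions and by one essentially self-adjoint difference
operator (\ref{D}). On conformal blocks this operator is realized by the
transport of solutions of the null-vector equation. Hence the quantization
by the quantum dilogarithm and the quantization by Virasoro blocks are the
same theory.

The proof does not cover $c=25$, nor holes of length exactly zero, since
Theorem~\ref{liouville} is not available there. The second restriction
omits only a null set in the decomposition of Kashaev's Hilbert space over
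the boundary lengths. The three-dimensional questions raised by the same
construction, among them the volume conjecture, are not settled here.

\section*{References}
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt\parsep1pt}
\small
\item L.F. Alday, D. Gaiotto, S. Gukov, Y. Tachikawa, H. Verlinde (2010).
Loop and surface operators in $N=2$ gauge theory and Liouville modular
geometry. arXiv:0909.0945.
\item B. Bakalov, A. Kirillov (2000). On the Lego--Teichm\"uller game.
Transform. Groups 5.
\item G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie (2026).
Virasoro conformal blocks and modular functor from Liouville CFT.
arXiv:2610.03540.
\item A.A. Belavin, A.M. Polyakov, A.B. Zamolodchikov (1984). Infinite
conformal symmetry in two-dimensional quantum field theory. Nucl. Phys.
B241.
\item L.O. Chekhov, V.V. Fock (1999). A quantum Teichm\"uller space.
Theor. Math. Phys. 120.
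\item N. Drukker, J. Gomis, T. Okuda, J. Teschner (2010). Gauge theory
loop operators and Liouville theory. arXiv:0909.1105.
\item T. Eguchi, H. Ooguri (1987). Conformal and current algebras on a
general Riemann surface. Nucl. Phys. B282.
\item C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas (2021). Segal's
axioms and bootstrap for Liouville theory. arXiv:2112.14859.
\item T. Hartman, C.A. Keller, B. Stoica (2014). Universal spectrum of 2d
conformal field theory in the large $c$ limit. arXiv:1405.5137.
\item R.M. Kashaev (1997). Quantization of Teichm\"uller spaces and the
quantum dilogarithm. Lett. Math. Phys. 43 (1998).
\item R.M. Kashaev (2000). On the spectrum of Dehn twists in quantum
Teichm\"uller theory. arXiv:math/0008148.
\item T. Liu, S. Ming, X. Sun, B. Wu, T. Yang (2025). Asymptotics of
$b$-$6j$ symbols and anti-de Sitter tetrahedra. arXiv:2511.20953.
\item G. Moore, N. Seiberg (1989). Classical and quantum conformal field
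theory. Commun. Math. Phys. 123.
\item I. Nidaiev, J. Teschner (2013). On the relation between the modular
double of $U_q(sl(2,\R))$ and the quantum Teichm\"uller theory.
arXiv:1302.3454.
\item B. Ponsot, J. Teschner (1999). Liouville bootstrap via harmonic
analysis on a noncompact quantum group. arXiv:hep-th/9911110.
\item J. Teschner (2003). On the relation between quantum Liouville theory
and the quantized Teichm\"uller spaces. arXiv:hep-th/0303149.
\item J. Teschner (2007). An analog of a modular functor from quantized
Teichm\"uller theory. Handbook of Teichm\"uller theory, Vol.~I.
arXiv:math/0510174.
\item J. Teschner, G.S. Vartanov (2014). $6j$ symbols for the modular
double, quantum hyperbolic geometry, and supersymmetric gauge theories.
arXiv:1202.4698.
\item J. Teschner, G.S. Vartanov (2015). Supersymmetric gauge theories,
quantization of $\mathcal M_{\rm flat}$, and conformal field theory. Adv.
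Theor. Math. Phys. 19.
\item H. Verlinde (1990). Conformal field theory, two-dimensional quantum
gravity and quantization of Teichm\"uller space. Nucl. Phys. B337.
\end{list}

\end{document}
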